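\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\dL}{{\mathbf L}}
\newcommand{\dten}{\otimes^{\mathbf L}}
\newcommand{\fq}{{\mathfrak q}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
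\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}

\begin{document}

\title[A linear bound in Fujita vanishing]{A linear bound in Fujita vanishing for arbitrary projective schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$-dimensional closed subscheme of $\PP^N$ over any field, with $r$-regular ideal sheaf, $r\geq 2$. We prove that tensoring with a numerically effective invertible sheaf raises the regularity of a coherent sheaf on $X$ by at most $(N+n)r$. Nothing is assumed about the singularities of $X$, and the order of growth in $r$ is the best possible. In characteristic zero we obtain a similar theorem for vector bundles. We deduce a form of Keeler's relative vanishing theorem which is uniform under base change, a bound for the torsion of the N\'eron--Severi group of any projective scheme, and an effective criterion for a twisted homogeneous coordinate ring to be generated in degrees $0$ and $1$.
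\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Fujita's Vanishing Theorem converts numerical positivity into vanishing of cohomology. Let $X$ be a projective scheme over a field and let $\F$ be a coherent sheaf on $X$. The theorem provides an integer $m_0$ such that
\begin{equation}\label{eq:fujita}
H^i(X,\F\otimes\calN(m))=0,\qquad i>0,\ m\geq m_0,
\end{equation}
simultaneously for all numerically effective (nef) invertible sheaves $\calN$ \cite{Fuj}, \cite[Theorem~1.4.35]{Laz}. Keeler extended it to schemes over a noetherian ring \cite[Theorem~1.5]{Ke}. It is the main ingredient in his characterization of ample filters, and through this in his results on twisted homogeneous coordinate rings. For other extensions, see \cite{Kur,Sun}.

The theorem is valuable because it holds on every projective scheme. Its proofs, however, give no value for $m_0$. They proceed by noetherian induction through the supports of auxiliary sheaves, and they use resolutions or alterations. On a smooth complex variety one can estimate $m_0$ by Kodaira vanishing, and there are explicit vanishing theorems in terms of defining equations for smooth or mildly singular varieties in characteristic zero \cite{BEL,dFE}. But Kodaira vanishing fails on singular varieties \cite{AJ} and in positive characteristic \cite{Ray}. For numerically trivial $\calN$, Kleiman bounds the regularity through the coefficients of a Hilbert polynomial \cite[Chapter~II]{Kl}. This does not apply to the family of all nef sheaves, which is unbounded.

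We show that $m_0$ has a simple linear bound in complete generality. Write $\reg\F$ for the Castelnuovo--Mumford regularity of $\F$.

\begin{theorem}\label{th:main}
Let $k$ be a field, let $X\subset\PP^N_k$ be a closed subscheme of dimension $n\geq1$, and let $r\geq2$ be an integer such that the ideal sheaf of $X$ is $r$-regular. Then
\[
\reg(\F\otimes\calN)\leq\reg\F+(N+n)r
\]
for all coherent sheaves $\F$ and all nef invertible sheaves $\calN$ on $X$.
\end{theorem}

Thus \eqref{eq:fujita} holds with $m_0=\reg\F+(N+n)r$. The scheme $X$ may be reducible or non-reduced and may have embedded components. The bound does not involve the characteristic. We know of no explicit value of $m_0$ in this generality in the literature. Already on plane curves the regularity can rise by $(r-1)/2$, so the dependence on $r$ cannot be better than linear (Example~\ref{ex:sharp}). We do not know whether $N+n$ can be replaced by a function of $n$ alone.

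Theorem~\ref{th:main} is a consequence of a finer statement, which treats each cohomological degree separately. It also gives a vanishing theorem of Le Potier type on arbitrary schemes.

\begin{theorem}\label{th:precise}
Let $X$, $n$, $r$ be as in Theorem~\ref{th:main}. Let $f_1,\dots,f_s$ be forms of degrees $d_1,\dots,d_s$ in the homogeneous ideal of $X$ whose common zero set is the underlying set of $X$, and put $\delta=d_1+\dots+d_s-N-1$. Let $\F$ be a $\rho$-regular coherent sheaf on $X$, and let $\E$ be an ample locally free sheaf on $X$ of constant positive rank. Suppose that $\E$ is invertible or that $k$ has characteristic zero. Then
\[
H^i(X,\F\otimes\E(m))=0
\]
for $\rk\E\leq i\leq n$ and $m\geq\rho+\delta+(n-i)r$.
\end{theorem}

The proof takes place in characteristic $p$. Let $\iota\colon X\to\PP^N$ be the inclusion and let $\calM=\F\otimes\E$. Although $X$ need not be Frobenius split, $\PP^N$ is. So, as in \cite{MR}, the cohomology of $\iota_*\calM$ embeds in that of its Frobenius pull-backs. These live on ever larger thickenings of $X$, and $\E$ need not extend to any thickening. We use Koszul complexes to come back to $X$, at the cost of the twist $\delta$ and of replacing $\calM$ by the complex $\dL\iota^*\iota_*\calM$. The central step, carried out in \S\ref{S:restriction}, shows that this complex is assembled from explicitly bounded twists of $\calM$ itself, up to an error which does not contribute to $H^i$. On these pieces only Serre's Vanishing Theorem is needed. After collecting facts about resolutions in \S\ref{S:review}, we prove both theorems in \S\ref{S:vanishing}.

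Since the bound is uniform, it passes to families. In \S\ref{S:filters} we give an effective criterion for ample filters and prove the following.

\begin{theorem}\label{th:relative}
Let $A$ be a noetherian ring, let $X\subset\PP^N_A$ be a closed subscheme, and let $\F$ be a coherent sheaf on $X$. There exists $m_0$ with the following property. If $A'$ is a noetherian $A$-algebra, and either $A'$ or $\F$ is flat over $A$, then
\[
H^i(X_{A'},\F_{A'}\otimes\calN(m))=0
\]
for all $i>0$, all $m\geq m_0$, and all invertible sheaves $\calN$ on $X_{A'}$ which are nef on every fiber.
\end{theorem}

The case $A'=A$ is \cite[Theorem~1.5]{Ke}. The present proof uses neither alterations, nor the Deligne--Illusie theorem, nor the Theorem of the Base. It also covers invertible sheaves which exist only after base change.

Two further applications close the paper. In \S\ref{S:torsion} we show that, over an algebraically closed field, the torsion subgroup of the N\'eron--Severi group of $X$ has order at most $2^{(10r)^{5N}}$. For smooth varieties, explicit bounds are due to Kweon \cite{Kw} and Gu \cite{Gu}. In \S\ref{S:rings} we treat multiplication of sections and twisted homogeneous coordinate rings.

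\section{Regularity and resolutions}\label{S:review}

A coherent sheaf $\F$ on $\PP^N_k$ is \emph{$\rho$-regular} if $H^i(\F(\rho-i))=0$ for all $i>0$, and $\reg\F$ is the infimum of such $\rho$. A $\rho$-regular sheaf is $(\rho+1)$-regular, $\F(\rho)$ is generated by global sections, and $\bigoplus_{t\geq\rho}H^0(\F(t))$ is generated in degree $\rho$ over the polynomial ring \cite[\S1.8]{Laz}. Regularity, ampleness and nefness are unchanged by extension of $k$.

\begin{notation}\label{not:main}
Unless a base ring is mentioned, $X\subset\PP=\PP^N_k$, $n$ and $r$ are as in Theorem~\ref{th:main}. We write $\iota\colon X\to\PP$ for the inclusion and $\calI$ for the ideal sheaf. Set
\[
S=k[x_0,\dots,x_N],\qquad I=\bigoplus_tH^0(\PP,\calI(t)),\qquad R=S/I.
\]
\end{notation}

A finitely generated graded $S$-module $B$ is $\rho$-regular if each $\Tor^S_j(B,k)$ lies in degrees $\leq\rho+j$. By the description of regularity through local cohomology \cite[Chapter~4]{Eis}, the ideal $I$ is $r$-regular, and $\bigoplus_{t\geq\rho}H^0(\F(t))$ is $\rho$-regular whenever $\F$ is. In particular $I$ is generated in degrees $\leq r$, and
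\begin{equation}\label{eq:torR}
\Tor_b^S(R,k)\text{ lies in degrees}\leq b+r-1\text{ for }b\geq1.
\end{equation}
The ideal sequence of $X$ shows that $\OO_X$ is $(r-1)$-regular.

We need to control resolutions over $R$. Estimates of the following kind are well known; compare \cite{AP}.

\begin{lemma}\label{lem:rate}
Let $B$ be a finitely generated graded $R$-module which is $\rho$-regular over $S$. Then $\Tor_j^R(B,k)$ lies in degrees $\leq\rho+j+\lfloor j/2\rfloor(r-2)$.
\end{lemma}

\begin{proof}
We use induction on $j$ and the change of rings spectral sequence
\[
E^2_{a,b}=\Tor_a^R(B,k)\otimes_k\Tor_b^S(R,k)\Longrightarrow\Tor^S_{a+b}(B,k).
\]
Take a non-zero element of $E^2_{j,0}$ of degree $w$. If it survives, then $w\leq\rho+j$. Otherwise $E^2_{j-b-1,b}$ is non-zero in degree $w$ for some $b\geq1$. Then induction and \eqref{eq:torR} give
\[
w\leq\rho+(j-b-1)+\Bigl\lfloor\frac{j-b-1}{2}\Bigr\rfloor(r-2)+(b+r-1)
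\leq\rho+j+\Bigl\lfloor\frac j2\Bigr\rfloor(r-2).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:resolution}
A $\rho$-regular coherent sheaf $\F$ on $X$ has a left resolution whose $j$th term is a finite direct sum of sheaves $\OO_X(-v)$ with $v\leq\rho+j(r-1)$.
\end{corollary}

\begin{proof}
Sheafify the minimal free resolution of $\bigoplus_{t\geq\rho}H^0(\F(t))$ over $R$.
\end{proof}

\begin{corollary}\label{cor:diagonal}
Let $T=R\otimes_kR$, graded by total degree, and let $J$ be the kernel of the multiplication map $T\to R$. Then $J$ has a resolution $P$ by finitely generated graded free $T$-modules such that $P_j$ is generated in degrees $\leq1+j(r-1)$.
\end{corollary}

\begin{proof}
Let $P$ be the minimal resolution. The degrees of the generators of $P_j$ are those occurring in $\Tor^T_{j+1}(R,k)$. A $T$-free resolution of $R$ is also a free resolution over the first factor of $T$. Tensoring it with $k$ over that factor gives a free resolution of $k$ over the second factor. Hence $\Tor^T_{j+1}(R,k)\cong\Tor^R_{j+1}(k,k)$. By Lemma~\ref{lem:rate} this lies in degrees at most
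\[
j+1+\lfloor(j+1)/2\rfloor(r-2)\leq j+1+j(r-2).\qedhere
\]
\end{proof}

\section{The derived restriction of a sheaf to its support}\label{S:restriction}

Let $D(X)$ be the bounded above derived category of quasi-coherent sheaves on $X$. We index complexes homologically, so that $\G[j]$ is the sheaf $\G$ placed in degree $j$. Hypercohomology keeps its usual indexing, so $\HH^i(\G[j])=H^{i+j}(\G)$. A complex is \emph{$a$-connective} if its homology vanishes in degrees $<a$.

When $X$ is singular, we have no useful bounds on the individual homology sheaves of $\dL\iota^*\iota_*\calM$. So we do not filter this complex by its homology. We filter it instead by derived powers of the ideal of the diagonal. Resolutions of the diagonal were applied to Frobenius and regularity by Arapura \cite{Ar} and Totaro \cite{To}. The argument for part (2) below is a version of Kelly's lemma on maps which vanish on homology \cite{Kel}.

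\begin{proposition}\label{prop:tower}
Let $\calM$ be a coherent sheaf on $X$. There are distinguished triangles
\[
\calW_{a+1}\to\calW_a\to\calC_a\to\calW_{a+1}[1],\qquad a\geq0,
\]
in $D(X)$, with $\calW_0=\dL\iota^*\iota_*\calM$, which have the following properties.
\begin{enumerate}
\item The object $\calC_a$ is represented by a complex in degrees $\geq0$ whose $j$th term is a finite direct sum of sheaves $\calM(-u)$ with $u\leq a+j(r-1)$.
\item The composite $\calW_a\to\calW_0$ factors through an $a$-connective object.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a finitely generated graded $R$-module $B$ whose associated sheaf is $\calM$. Let $T$, $J$, $P$ be as in Corollary~\ref{cor:diagonal}. Write $x_\nu$ for the variables in the first factor of $T$ and $y_\nu$ for those in the second, so that $J$ is generated by the $x_\nu-y_\nu$. Restricting a graded $T$-module to the second factor and sheafifying is an exact functor. We construct the triangles in the derived category of graded $T$-modules and then apply this functor.

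Let $K$ be the Koszul complex over $T$ on $x_0-y_0,\dots,x_N-y_N$, and set
\[
W=K\otimes_T(B\otimes_kR).
\]
The $x_\nu-y_\nu$ form a regular sequence on $B\otimes_kS=B[y_0,\dots,y_N]$, with quotient $B$. So their Koszul complex on $B\otimes_kS$ is a graded free resolution of $B$ over $S=k[y_0,\dots,y_N]$, possibly of infinite rank. Its tensor product with $R$ over $S$ is $W$. Therefore $W$ sheafifies to $\dL\iota^*\iota_*\calM$. The complex $W$ is $0$-connective, and its homology is killed by $J$, being Koszul homology.

Let $\epsilon\colon P\to T$ be the composite $P\to J\subset T$. Put $W_a=P^{\otimes a}\otimes_TW$, with all tensor products over $T$, and let $C_a$ be the cone of
\[
\epsilon\otimes1\colon W_{a+1}=P\otimes_TW_a\to W_a.
\]

We prove (1). The cone $P'$ of $\epsilon$ is a $T$-free resolution of $R$. It is also a free resolution of $R$ over the first factor of $T$. Hence the $T$-linear map
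\[
P'\otimes_T(B\otimes_kR)=P'\otimes_RB\longrightarrow B
\]
is a quasi-isomorphism, where $T$ acts on the target through $T/J=R$. It follows that
\[
C_a=P'\otimes_TW_a\simeq(P^{\otimes a}\otimes_TK)\otimes_TB.
\]
The $j$th term of $P^{\otimes a}\otimes_TK$ is the sum of the modules $P_{j_1}\otimes\dots\otimes P_{j_a}\otimes K_b$ with $j_1+\dots+j_a+b=j$. Each is free of finite rank, generated in degrees at most
\[
a+(j_1+\dots+j_a)(r-1)+b\leq a+j(r-1).
\]
This gives (1).

For (2), we show by induction that $W_a\to W$ factors through the canonical truncation $\tau_{\geq a}W\to W$. This is clear for $a=0$. Suppose that $\alpha\colon W_a\to\tau_{\geq a}W$ is such a factorization. Since $\epsilon\otimes1$ is a natural transformation, the composite $W_{a+1}\to W_a\to\tau_{\geq a}W$ equals
\[
P\otimes_TW_a\xrightarrow{1\otimes\alpha}P\otimes_T\tau_{\geq a}W\xrightarrow{\epsilon\otimes1}\tau_{\geq a}W.
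\]
Compose the second arrow with $\tau_{\geq a}W\to H_a(W)[a]$. The result is a morphism from an $a$-connective complex to a module placed in degree $a$, so it is determined by its effect on $H_a$. That effect is the multiplication map $J\otimes_TH_a(W)\to H_a(W)$, which is zero. Hence the second arrow lifts to $\tau_{\geq a+1}W$.
\end{proof}

\section{Effective vanishing}\label{S:vanishing}

Until the proof of Theorem~\ref{th:precise}, the field $k$ is perfect of characteristic $p>0$. We write $q=p^e$, and $\Phi_q$ denotes the $e$th power of the absolute Frobenius morphism of $X$ or of $\PP$. Fix $i$ with $1\leq i\leq n$.

The next definition adapts Arapura's Frobenius amplitude \cite{Ar} to complexes.

\begin{definition}
For an integer $c$, let $V^i(c)$ be the class of objects $\calC$ of $D(X)$ with the following property. For every coherent sheaf $\calQ$ on $X$ there exists $q_0$ such that
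\[
\HH^j(X,\dL\Phi_q^*\calC\dten\calQ(t))=0
\]
for all $j\geq i$, $q\geq q_0$ and $t\geq qc$.
\end{definition}

\begin{lemma}\label{lem:formal}
The class $V^i(c)$ has the following properties.
\begin{enumerate}
\item It is closed under extensions and under the shift $[1]$.
\item It contains all $(n-i+1)$-connective objects.
\item Let $\calC'\to\calC\to\calC''\to\calC'[1]$ be a distinguished triangle. If $\calC''\in V^i(c)$ and $\calC'\to\calC$ factors through an object of $V^i(c)$, then $\calC\in V^i(c)$.
\item Let $\G_\bullet$ be a complex of quasi-coherent sheaves in degrees $\geq0$. If $\G_j[j]\in V^i(c)$ for $0\leq j\leq n-i$, then $\G_\bullet\in V^i(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The long exact sequence of hypercohomology gives (1). It also gives (3), since in the relevant range the map induced by $\calC'\to\calC$ is both surjective and zero. Derived pull-back and derived tensor product with a sheaf preserve connectivity, and $X$ has cohomological dimension at most $n$. This proves (2). Finally, $\G_\bullet$ is an iterated extension of the $\G_j[j]$ with $j\leq n-i$ and of the complex formed by the remaining terms. So (4) follows from (1) and (2).
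\end{proof}

Consider the following condition on a locally free sheaf $\E$ on $X$:
\begin{equation}\label{eq:amplitude}
\text{for each coherent }\calQ,\quad H^j(X,\Phi_q^*\E\otimes\calQ)=0\text{ for }j\geq i\text{ and }q\gg0.
\end{equation}
An ample invertible sheaf satisfies \eqref{eq:amplitude} by Serre's Vanishing Theorem.

\begin{lemma}\label{lem:bundle}
If $\E$ satisfies \eqref{eq:amplitude}, then $\E(-u)\in V^i(c)$ for all $u\leq c$.
\end{lemma}

\begin{proof}
Fix $\calQ$ and put $\G=\Phi_q^*\E\otimes\calQ$. We must show that for $q\gg0$ we have $H^j(\G(t))=0$ for all $j\geq i$ and all $t\geq0$. By \eqref{eq:amplitude}, the vanishing holds for $-N\leq t\leq0$ once $q$ is large. The Koszul complex on $x_0,\dots,x_N$ gives exact sequences
\[
0\to\G(t-N)\to\dots\to\G(t)^{\oplus(N+1)}\to\G(t+1)\to0.
\]
So the vanishing follows for all larger $t$ by induction, with the same $q$.
\end{proof}

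\begin{proposition}\label{prop:restriction}
Let $\F$ be a $\rho$-regular coherent sheaf on $X$, let $\E$ satisfy \eqref{eq:amplitude}, and let $\calM=\F\otimes\E$. Then
\[
\dL\iota^*\iota_*\calM\in V^i\bigl(\rho+(n-i)r\bigr).
\]
\end{proposition}

\begin{proof}
Put $\ell=n-i$ and $c=\rho+\ell r$. We claim that
\begin{equation}\label{eq:pieces}
\calM(-u)[j]\in V^i(c)\quad\text{if }0\leq j\leq\ell\text{ and }u\leq\ell+j(r-1).
\end{equation}
By Corollary~\ref{cor:resolution}, this object is represented by a complex whose term in degree $j+j'$, for $j'\geq0$, is a finite sum of sheaves $\E(-u-v)$ with $v\leq\rho+j'(r-1)$. When $j+j'\leq\ell$ we have
\[
u+v\leq\rho+\ell+\ell(r-1)=c.
\]
So \eqref{eq:pieces} follows from Lemma~\ref{lem:bundle} and parts (1) and (4) of Lemma~\ref{lem:formal}.

Now take the triangles of Proposition~\ref{prop:tower}. By \eqref{eq:pieces} and Lemma~\ref{lem:formal}(4), the objects $\calC_0,\dots,\calC_\ell$ lie in $V^i(c)$. The cone of $\calW_{\ell+1}\to\calW_0$ is an iterated extension of them, so it lies in $V^i(c)$ as well. The morphism itself factors through an $(\ell+1)$-connective object. Parts (2) and (3) of Lemma~\ref{lem:formal} give $\calW_0\in V^i(c)$.
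\end{proof}

It remains to pass from this asymptotic information to the cohomology of $\calM$ itself.

\begin{proposition}\label{prop:descent}
Let $f_1,\dots,f_s$ and $\delta$ be as in Theorem~\ref{th:precise}. Let $\calM$ be a coherent sheaf on $X$ with $\dL\iota^*\iota_*\calM\in V^i(c)$. Then $H^i(X,\calM(m))=0$ for $m\geq c+\delta$.
\end{proposition}

\begin{proof}
Fix $m\geq c+\delta$, and put
\[
\G_q=\Phi_q^*\iota_*\calM,\qquad m_q=qm+(N+1)(q-1).
\]
The ring $S$ is free over its subring of $q$th powers, and the monomials with all exponents less than $q$ form a basis. So $\Phi_q$ is flat on $\PP$, and the basis element $(x_0\cdots x_N)^{q-1}$ makes $\OO_\PP$ a direct summand of $\Phi_{q*}\OO_\PP((N+1)(q-1))$. By the projection formula, there is an injection
\begin{equation}\label{eq:split}
H^i(X,\calM(m))\hookrightarrow H^i(\PP,\G_q(m_q)).
\end{equation}

Let $\calK$ and $\calK_q$ be the Koszul complexes on $\PP$ of $f_1,\dots,f_s$ and of $f_1^q,\dots,f_s^q$, each with $\OO_\PP$ in degree $0$. The $f_\nu$ kill $\iota_*\calM$, so the $f_\nu^q$ kill $\G_q$. Thus $\G_q\otimes\calK_q$ has zero differential, and $\G_q$ is a direct summand of it. In view of \eqref{eq:split}, it suffices to show that
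\begin{equation}\label{eq:goal}
\HH^i(\PP,\G_q\otimes\calK_q(m_q))=0\quad\text{for }q\gg0.
\end{equation}

For a form $f$ of degree $d$, let $\calK(f)$ be the cone of $f\colon\OO_\PP(-d)\to\OO_\PP$. The factorization $f^{a+1}=f^a\cdot f$ gives a distinguished triangle
\[
\calK(f)(-ad)\to\calK(f^{a+1})\to\calK(f^a)\to\calK(f)(-ad)[1].
\]
Applying this to each $f_\nu$, we find that $\calK_q(m_q)$ is an iterated extension of the complexes $\calK(t)$, where $t=m_q-\sum a_\nu d_\nu$ and $0\leq a_\nu\leq q-1$. Each such $t$ satisfies
\[
t\geq qm-(q-1)\delta\geq qc+\delta.
\]

The homology sheaves of $\calK$ are supported on $X$, so they are killed by a power of $\calI$. Hence $\calK$ is an iterated extension of finitely many objects $\iota_*\calQ[b]$, with $\calQ$ coherent on $X$ and $b\geq0$. These objects do not depend on $q$. Frobenius commutes with $\iota$, so the projection formula gives
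\[
\HH^i(\PP,\G_q\dten\iota_*\calQ(t)[b])\cong
\HH^{i+b}\bigl(X,\dL\Phi_q^*(\dL\iota^*\iota_*\calM)\dten\calQ(t)\bigr).
\]
Apply the definition of $V^i(c)$ to the finitely many sheaves $\calQ(\delta)$. It shows that for $q\gg0$ the right side vanishes for all $t\geq qc+\delta$. This proves \eqref{eq:goal}.
\end{proof}

For bundles of higher rank we use the following theorem of Arapura. It is not needed for invertible sheaves.

\begin{proposition}[{\cite[Theorem~6.1]{Ar}}]\label{prop:arapura}
Let $\E$ be an ample locally free sheaf on a projective variety $Y$ over a field of characteristic zero. Then $(Y,\E)$ has a model over a finitely generated $\ZZ$-subalgebra $D$ of the field such that \eqref{eq:amplitude} holds, with $i=\rk\E$, on the fibers over all closed points of a dense open subset of $\Spec D$.\qed
\end{proposition}

In \cite{Ar} the condition is stated for locally free $\calQ$. It is shown in \cite[\S2]{Ar} that it then holds for all coherent $\calQ$.

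\begin{proof}[Proof of Theorem~\ref{th:precise}]
We may take $k$ algebraically closed. In positive characteristic, $\E$ is an ample invertible sheaf, and the theorem follows from Propositions~\ref{prop:restriction} and~\ref{prop:descent}.

Suppose that $k$ has characteristic zero, and fix $i$ and $m$ as in the statement. Spread out $X$, its reduced irreducible components $Y_\mu$, the forms $f_\nu$ and the sheaves $\F$, $\E$ over a finitely generated $\ZZ$-subalgebra $D\subset k$. After localizing $D$, the models of $X$ and $\F$ are flat over $D$ and the model of $\E$ is locally free. After localizing again, the following statements hold on every fiber: $X$ has dimension $n$; its ideal sheaf is $r$-regular; $\F$ is $\rho$-regular; and the underlying set of $X$ is both the zero set of the $f_\nu$ and the union of the $Y_\mu$.

We claim that $\E$ satisfies \eqref{eq:amplitude} on some closed fiber. If $\E$ is invertible, this follows from the openness of ampleness. In general, after enlarging $D$, Proposition~\ref{prop:arapura} gives a closed point over which \eqref{eq:amplitude} holds on each $Y_\mu$. Any coherent sheaf on that fiber of $X$ has a finite filtration in which each quotient is a sheaf on the fiber of some $Y_\mu$. This proves the claim.

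The residue field of a closed point is finite, hence perfect. So Propositions~\ref{prop:restriction} and~\ref{prop:descent} show that $H^i(\F\otimes\E(m))$ vanishes on this fiber. By semicontinuity it vanishes on the generic fiber, and therefore over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may take $k$ infinite. Since $I_r$ generates $\calI(r)$, at most $N+1$ general elements of $I_r$ cut out $X$ as a set. So we may assume $\delta\leq(N+1)(r-1)$. Let $\F$ be $\rho$-regular, and apply Theorem~\ref{th:precise} to the ample sheaf $\E=\calN(1)$. For $1\leq i\leq n$, we get $H^i(\F\otimes\calN(m-i))=0$ whenever
\[
m\geq\rho+(N+1)(r-1)+(n-i)r+i+1=\rho+(N+n+1-i)r-(N-i).
\]
Since $1\leq i\leq N$, the right side is at most $\rho+(N+n)r$.
\end{proof}

The following example shows that a bound of smaller order in $r$ is impossible.

\begin{example}\label{ex:sharp}
Let $k$ be algebraically closed, and let $X\subset\PP^2$ be a smooth curve of odd degree $r\geq3$ and genus $g$. Its ideal sheaf is $r$-regular and $\omega_X\cong\OO_X(r-3)$. A general invertible sheaf $\F$ of degree $g-1$ has no cohomology, so $\reg\F=1$. The sheaf $\calN=\F^{-1}((r-3)/2)$ has degree $0$ and is thus nef. But $\F\otimes\calN=\OO_X((r-3)/2)$ has regularity $(r+1)/2$. The regularity has risen by $(r-1)/2$, while Theorem~\ref{th:main} allows $3r$.
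\end{example}

\section{Ample filters and base change}\label{S:filters}

For an invertible sheaf $\LL$ on $X$, let $\theta(\LL)$ be the least integer $t$ such that $\LL(t)$ is nef. It depends only on the numerical class of $\LL$. It determines the regularity of $\LL$ up to an explicit error.

\begin{corollary}\label{cor:threshold}
For every invertible sheaf $\LL$ on $X$,
\[
\theta(\LL)\leq\reg\LL<\theta(\LL)+(N+n+1)r.
\]
In particular, if $\calN$ is nef, then $\calN(m)$ is very ample for $m\geq(N+n+1)r$.
\end{corollary}

\begin{proof}
The sheaf $\LL(\reg\LL)$ is generated by global sections, hence nef. For the upper bound, apply Theorem~\ref{th:main} to $\F=\OO_X(-\theta(\LL))$ and the nef sheaf $\LL(\theta(\LL))$, recalling that $\reg\OO_X\leq r-1$. The last claim holds because $\calN(m-1)$ is then generated by global sections.
\end{proof}

Let $\{\LL_\alpha\}$ be a family of invertible sheaves indexed by a directed set. Following \cite{Ke}, it is an \emph{ample filter} if for each coherent $\F$ the higher cohomology of $\F\otimes\LL_\alpha$ vanishes for all large $\alpha$. By \cite[Theorem~1.3]{Ke}, this is equivalent to $\theta(\LL_\alpha)\to-\infty$. Theorem~\ref{th:main} tells how far along the filter one has to go.

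\begin{corollary}
Let $\F$ be a $\rho$-regular coherent sheaf on $X$. Then $\F\otimes\LL_\alpha$ is generated by global sections and has no higher cohomology as soon as $\theta(\LL_\alpha)\leq-\rho-(N+n)r$.\qed
\end{corollary}

We now turn to families. Let $B$ be a noetherian ring and let $\G$ be a coherent sheaf on $\PP^N_B$ which is flat over $B$. By cohomology and base change \cite[Theorem~III.12.11]{Ha}, the higher cohomology of $\G$ vanishes if and only if the higher cohomology of every fiber of $\G$ vanishes. We use this repeatedly. For sheaves which are not flat we pass to associated graded sheaves and use formal functions, following \cite[\S4]{Ke}.

\begin{proof}[Proof of Theorem~\ref{th:relative}]
By generic flatness and noetherian induction, $\Spec A$ is covered by finitely many locally closed affine subschemes over which $X$ is flat. Over each of them the ideal sheaf of $X$ is flat and restricts to the ideal sheaves of the fibers. So by Serre's Vanishing Theorem there is one $r\geq2$ such that every fiber of $X$ has $r$-regular ideal sheaf. The same $r$ works after any base change.

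Let $B$ be a noetherian $A$-algebra, and let $\G$ be a coherent sheaf on $X_B$, flat over $B$, all of whose fibers are $\rho$-regular. Let $B'$ be a noetherian $B$-algebra, and let $\calN$ be an invertible sheaf on $X_{B'}$ which is nef on every fiber. Apply Theorem~\ref{th:main} on the fibers of positive dimension; the other fibers have no higher cohomology. We obtain
\begin{equation}\label{eq:flat}
H^i(X_{B'},\G_{B'}\otimes\calN(m))=0,\qquad i>0,\ m\geq\rho+2Nr.
\end{equation}
If $\F$ is flat over $A$, then its fibers have bounded regularity, and the theorem follows.

Now let $\F$ be arbitrary. Fix a prime $\fq$ of $A$ and put $\G_j=\fq^j\F/\fq^{j+1}\F$. The ring $\Gamma=\bigoplus\fq^j/\fq^{j+1}$ is of finite type over the domain $A/\fq$, and $\bigoplus_j\G_j$ is the direct image of a coherent sheaf on $\PP^N_\Gamma$. By generic flatness there is $a\in A\setminus\fq$ such that all $(\G_j)_a$ are flat over $B=(A/\fq)_a$. By Serre's Vanishing Theorem on $\PP^N_\Gamma$, there is $\rho$ such that $H^i(\G_j(t))=0$ for all $j$, all $i>0$ and all $t\geq\rho-N$. Hence all fibers of all $(\G_j)_a$ are $\rho$-regular.

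Let $A'$ be flat over $A$, let $\calN$ be as in the theorem, and let $m\geq\rho+2Nr$. Put $\F'=\F\otimes_AA'_a$ and $B'=A'_a/\fq A'_a$. By flatness,
\[
\fq^j\F'/\fq^{j+1}\F'\cong(\G_j)_a\otimes_BB'.
\]
So \eqref{eq:flat} and induction on $j$ give $H^i((\F'/\fq^j\F')\otimes\calN(m))=0$ for all $j$ and all $i>0$. By the theorem on formal functions \cite[4.1.7]{EGA}, the finite $A'_a$-module $H^i(\F'\otimes\calN(m))$ has zero $\fq$-adic completion. By Nakayama's Lemma, $H^i(\F_{A'}\otimes\calN(m))$ therefore vanishes at every prime of $A'$ lying over $V(\fq)\cap\Spec A_a$.

Neither $a$ nor $\rho$ depends on $A'$ or $\calN$. By noetherian induction, finitely many of the sets $V(\fq)\cap\Spec A_a$ cover $\Spec A$. Take $m_0$ to be the largest of the corresponding numbers $\rho+2Nr$.
\end{proof}

\section{Torsion in the N\'eron--Severi group}\label{S:torsion}

In this section $k$ is algebraically closed, and $\NS(X)$ is $\Pic X$ modulo algebraic equivalence. As in \cite{Kw}, we bound its torsion by counting components of a parameter space. Here the space parametrizes linear resolutions, and Corollary~\ref{cor:threshold} controls its size.

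\begin{theorem}
The torsion subgroup of $\NS(X)$ has order at most $2^{(10r)^{5N}}$.
\end{theorem}

\begin{proof}
Put $m=(N+n+1)r$ and $\beta=(10r)^N$. Since $m\leq3Nr$ and $r\geq2$,
\[
\dim S_m=\binom{N+m}{N}\leq\bigl(2.72\,(1+3r)\bigr)^N\leq\beta.
\]

Let $\LL$ be an invertible sheaf whose class in $\NS(X)$ is torsion. Then $\LL$ is nef, so it is $m$-regular by Corollary~\ref{cor:threshold}. For each $t$, the function $a\mapsto\chi(\LL^a(t))$ is a polynomial \cite[Chapter~I]{Kl}. It is constant on the multiples of the order of the class, so it is constant. Thus $\LL$ and $\OO_X$ have the same Hilbert polynomial.

The module $B=\bigoplus_{t\geq0}H^0(\LL(m+t))$ is $0$-regular and generated in degree $0$. So its minimal resolution over $S$ is linear:
\[
0\to S(-N-1)^{b_{N+1}}\to\dots\xrightarrow{\phi_2}S(-1)^{b_1}\xrightarrow{\phi_1}S^{b_0}\to B\to0.
\]
The $b_j$ are determined by the Hilbert series of $B$, and hence do not depend on $\LL$. We have $b_0=h^0(\OO_X(m))\leq\dim S_m\leq\beta$. Computing $\Tor^S(B,k)$ by the Koszul complex gives $b_j\leq\binom{N+1}{j}\beta$. Fix a basis $\{g\}$ of $I_r$. Each $g$ kills $B$, so there is a $b_1\times b_0$ matrix $\psi_g$ of forms of degree $r-1$ with $\phi_1\psi_g=g\cdot\mathrm{id}$.

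Consider the affine space of all tuples $(\phi_j,\psi_g)$ of matrices of these sizes and degrees. Its dimension $\Delta$ satisfies
\[
\Delta\leq(N+1)4^{N+1}\beta^2+(N+1)\beta^4\leq\beta^5,
\]
since $\beta\geq20^N$. Let $Z$ be the reduced closed subscheme given by $\phi_j\phi_{j+1}=0$ and $\phi_1\psi_g=g\cdot\mathrm{id}$. These equations have degree at most $2$ in the coordinates. So $Z$ has at most $2^\Delta$ irreducible components, by the B\'ezout inequality \cite[Proposition~2.3]{HS}.

The cokernel $\G$ of the universal $\phi_1$ is killed by $I_r$, so it is a sheaf on $X\times Z$. Let $U\subset Z$ be the largest open set such that $\G$ is invertible on $X\times U$. Let $z\in Z$ be a point arising from $\LL$ as above. The universal complex restricts over $z$ to a resolution of $\LL(m)$. Hence $\G$ is flat over $Z$ along $X\times\{z\}$ \cite[Tag~00MI]{St}. Its fiber there is invertible, so $\G$ is invertible along $X\times\{z\}$. As $X$ is proper, $z\in U$.

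Points in the same irreducible component of $U$ give algebraically equivalent sheaves. So there are at most $2^\Delta$ torsion classes.
\end{proof}

\section{Twisted homogeneous coordinate rings}\label{S:rings}

We return to an arbitrary field $k$ and put $m=(N+n+1)r$. Because Theorem~\ref{th:main} is uniform in $\F$, it can be applied to kernels of evaluation maps.

\begin{proposition}\label{prop:multiplication}
Let $\LL$ and $\LL'$ be invertible sheaves on $X$ such that $\LL(-m)$ and $\LL'(-m)$ are nef. Then the multiplication map
\[
H^0(X,\LL)\otimes_kH^0(X,\LL')\to H^0(X,\LL\otimes\LL')
\]
is surjective.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:threshold}, $\LL$ is $0$-regular. So there is an exact sequence
\[
0\to\G\to H^0(\LL)\otimes_k\OO_X\to\LL\to0.
\]
We claim that $\G$ is $r$-regular. We have $H^j(\OO_X(r-j))=0$ for $j\geq1$ and $H^{j-1}(\LL(r-j))=0$ for $j\geq2$. Also $H^0(\LL)\otimes H^0(\OO_X(r-1))\to H^0(\LL(r-1))$ is surjective. The claim follows from the long exact sequence.

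Now apply Theorem~\ref{th:main} to $\G(m)$ and the nef sheaf $\LL'(-m)$. It gives
\[
\reg(\G\otimes\LL')\leq r-m+(N+n)r=0.
\]
Hence $H^1(\G\otimes\LL')=0$, and the multiplication map is surjective.
\end{proof}

Let $\sigma$ be a $k$-automorphism of $X$ and let $\LL$ be an invertible sheaf. Set $\LL_j=\LL\otimes\sigma^*\LL\otimes\dots\otimes(\sigma^{j-1})^*\LL$. The twisted homogeneous coordinate ring of \cite{AV} is
\[
B(X,\sigma,\LL)=\bigoplus_{j\geq0}H^0(X,\LL_j),
\]
where the product of $a\in H^0(\LL_j)$ and $b\in H^0(\LL_{j'})$ is $a\otimes(\sigma^j)^*b$. When $\LL$ is $\sigma$-ample, some Veronese subring is generated in degrees $0$ and $1$ \cite[\S7]{Ke}. We obtain a numerical criterion with a constant that is independent of $\sigma$. It requires no hypothesis on the action of $\sigma$ on $\NS(X)$.

\begin{corollary}
Let $\sigma$ be any $k$-automorphism of $X$. If $\LL(-m)$ and $(\sigma^*\LL)(-m)$ are nef, then $B(X,\sigma,\LL)$ is generated in degrees $0$ and $1$.
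\end{corollary}

\begin{proof}
The sheaf $\LL$ is nef, and so are its pull-backs by powers of $\sigma$. Hence $(\sigma^*\LL_j)(-m)$ is nef for all $j\geq1$. By Proposition~\ref{prop:multiplication}, the map $H^0(\LL)\otimes H^0(\sigma^*\LL_j)\to H^0(\LL_{j+1})$ is surjective for all $j\geq1$.
\end{proof}

\end{document}
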